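\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\numberwithin{equation}{section}

\title[Curvature estimates for convex solutions]{The fully nonlinear equations whose convex solutions have curvature estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For convex solutions of $F(\kappa)=\psi(X,\nu)$ with an arbitrary positive right hand side, curvature estimates hold when $F=\sigma_k$ and fail when $F=\sigma_k/\sigma_l$. Li, Ren and Wang asked which equations have such estimates. We prove them for every concave $F$ satisfying $\sum_iF_i(1+\kappa_i^2)\ge c\,\kappa_{\max}$. Under a mild regularity assumption, this inequality is also necessary once hypersurfaces with boundary are allowed. We also prove the estimates for every nonnegative linear combination of elementary symmetric polynomials, concave or not.
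\end{abstract}
\maketitle

\section{Introduction}

An a priori bound for the curvature is the main step in solving a prescribed curvature equation. Let $M\subset\R^{n+1}$, $n\ge2$, be a hypersurface with position vector $X$, outer normal $\nu$ and principal curvatures $\ka_1\ge\dots\ge\ka_n$. We consider
\begin{equation}\label{eq}
F(\ka(X))=\psi(X,\nu(X)),
\end{equation}
where $F$ is symmetric and $\psi>0$. The normal enters the right hand side in Alexandrov's problem \cite{GG} and in the problem of prescribed curvature measures \cite{GLL}, among others.

For general concave $F$, estimates are known when $\psi$ is independent of $\nu$ \cite{CNS}, and for Hessian equations when $\psi$ is convex in the gradient \cite{G,GJ}. For arbitrary $\psi$, Guan-Ren-Wang \cite{GRW} obtained the estimate for closed convex solutions with $F=\sigma_k$. Chu \cite{Chu} simplified their proof, and Lu \cite{Lu} treated semi-convex solutions. For $k$-convex solutions, the estimate was proved for $k=2$ in \cite{GRW} and for $k=n-1,n-2$ by Ren-Wang \cite{RW1,RW2}. Recently Yan \cite{Yan} reached $k\ge n/2$; see also Yang \cite{Yang}.

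On the other hand, \cite{GRW} shows that the estimate fails for $\sigma_k/\sigma_l$, even for convex solutions. Li-Ren-Wang \cite{LRW} therefore asked which elliptic equations have curvature estimates for every right hand side, and proposed symmetric polynomials as candidates. They proved the estimate for convex solutions with $F=\sum\alpha_s\sigma_s$, $\alpha_s\ge0$, under a quotient concavity assumption, their Condition (Q). They deduced that assumption from a real root assumption, their Condition (C). A real root assumption is also made in the recent work \cite{DXZ}.

In this paper we answer their question for convex solutions of concave equations. Let $\Gamma_n$ be the positive cone, and write $F_i,F_{ij}$ for the derivatives of $F$. Our first condition is the usual structure, and the second is the decisive one.

\medskip
\noindent{\bf Condition (A)}: $F$ is symmetric, continuous and concave on $\overline\Gamma_n$, with $F(0)=0$. It extends as a $C^2$ function near every point where it is positive. In $\Gamma_n$ we have $F>0$ and $F_i>0$.

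\medskip
\noindent{\bf Condition (G)}: For every $b\ge1$ there is $c>0$ such that
\[
\cT(\ka):=\sum_iF_i(\ka)(1+\ka_i^2)\ge c\,\ka_1
\]
whenever $\ka\in\overline\Gamma_n$, $1/b\le F(\ka)\le b$ and $\ka_1\ge1/c$.

\medskip
We state the estimate in a form that allows a boundary. Given $R\ge1$, let $K$ be a convex body and $\psi\in C^2(\overline B_R\times\mathbb S^n)$, with
\begin{equation}\label{data}
B_{1/R}\subset K\subset B_R,\qquad \psi\ge1/R,\qquad \|\psi\|_{C^2}\le R.
\end{equation}
Let $M$ be a relatively open part of $\partial K$ of class $C^4$. Denote by $M_r$ the compact set of points of $M$ at distance at least $r$ from $\partial K\setminus M$. We say that $F$ \emph{has curvature estimates} if there is $C=C(F,R)$ such that every such solution of \eqref{eq} satisfies
\begin{equation}\label{E}
\sup_M\ka_1\le C\Big(\frac1r+\sup_{M\setminus M_r}\ka_1\Big),\qquad 0<r\le1.
\end{equation}
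For a closed hypersurface $M=\partial K$ the last term is absent, and \eqref{E} is the estimate of \cite{GRW,LRW}:
\begin{equation}\label{closed}
\max_M\ka_1\le C(F,R).
\end{equation}

\begin{theo}\label{suff}
If $F$ satisfies Conditions (A) and (G), then $F$ has curvature estimates. In particular, closed convex solutions of \eqref{eq} satisfy \eqref{closed}.
\end{theo}

The special case $\sum F_i\ge c\ka_1$ is accessible to the standard maximum principle, as noted in \cite[Section 5]{LRW} following \cite{GJ}. The inequality $\sum F_i\ka_i^2\ge c\ka_1$ appears, together with a stronger concavity assumption, in Gerhardt's class $(K^*)$ \cite{Ge}.

For the converse we assume some regularity of $F$.

\medskip
\noindent{\bf Condition (R)}: There is $C$ such that $|\ka_jF_{ij}|\le CF_i$ in $\Gamma_n$ for all $i,j$.

\medskip
This holds if each $F_i$ is a sum of products of real powers of polynomials with nonnegative coefficients. It therefore covers powers of such polynomials and of the quotients $\sigma_k/\sigma_l$, together with their sums and products.

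\begin{theo}\label{nec}
Let $F$ satisfy Conditions (A) and (R). Then $F$ has curvature estimates if and only if it satisfies Condition (G).
\end{theo}

For polynomials, Condition (G) turns out to be automatic. For the operators of \cite{LRW} we can remove concavity as well, so that neither Condition (Q) nor Condition (C) is needed.

\begin{theo}\label{poly}
A nonzero symmetric polynomial $Q$ has curvature estimates in each of the following cases:

{\rm(i)} some positive power of $Q$ satisfies Condition (A);

{\rm(ii)} $Q=\sum_{s=1}^n\alpha_s\sigma_s$ with arbitrary coefficients $\alpha_s\ge0$.
\end{theo}

Case (ii) is not contained in case (i). For $n=4$ the Hessian of $\sigma_2+\sigma_4$ has two positive eigenvalues near $(2,2,0,0)$, so its superlevel sets are not all convex.

For functions comparable to a monomial, the characterization also holds among closed hypersurfaces alone.

\begin{theo}\label{mono}
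Let $F$ satisfy Condition (A) and be homogeneous of degree one. Suppose that $F/(\ka_1^{\gamma_1}\cdots\ka_n^{\gamma_n})$ lies between two positive constants for $\ka_1\ge\dots\ge\ka_n>0$. Then \eqref{closed} holds for all $R$ and all closed convex solutions if and only if $\gamma_1>0$.
\end{theo}

The proofs in \cite{GRW,LRW,Chu} absorb a negative third order term by algebraic properties of $\sigma_k$, which a general concave function does not have. We argue across scales instead. A very large curvature makes $K$ look as if it had a corner of definite size. We measure corners by mollifying the gauge function of $K$, and show that the largest one grows by a fixed amount whenever the scale is multiplied by a fixed factor. This can happen only a bounded number of times. The idea of putting a comparison function in the test function comes from Chou-Wang \cite{CW} and B.~Guan \cite{G}, and Urbas \cite{U} used a mollification of the solution for this purpose.

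We shall need two known lemmas. A symmetric function is also regarded as a function of symmetric matrices, with derivatives $F'$ and $F''$. Under Condition (A) it is concave and increasing on nonnegative matrices, and
\begin{equation}\label{basic}
\sum F_i\ka_i\le F,\qquad F(t\ka)\ge tF(\ka)\quad(0\le t\le1),\qquad F_1\le\dots\le F_n.
\end{equation}

\begin{lemm}[\cite{Ball}]\label{ball}
A symmetric $C^2$ function $F$ is $C^2$ as a function of matrices. At $A=\operatorname{diag}(\ka)$,
\[
F''[B,B]=\sum_{p,q}F_{pq}B_{pp}B_{qq}+\sum_{p\ne q}\frac{F_p-F_q}{\ka_p-\ka_q}B_{pq}^2,
\]
where the quotient is understood as a limit if $\ka_p=\ka_q$.
\end{lemm}

\begin{lemm}[{\cite[Lemma 5]{BCD}}]\label{bcd}
Let $h_{ij}$ be the second fundamental form. If a $C^2$ function $v$ touches $\ka_1$ from above at a point, then in a principal frame at that point
\[
v_i=h_{11i},\qquad v_{ii}\ge h_{11ii}+2\sum_{\ka_p<\ka_1}\frac{h_{1pi}^2}{\ka_1-\ka_p}.
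\]
\end{lemm}

Section 2 proves Theorem \ref{suff}, and Section 3 treats polynomials. Section 4 proves the necessity of Condition (G). The last section proves Theorem \ref{mono}.

\section{The curvature estimates}

We work in a slightly wider setting, which will also serve in Section 3. Let $F$ satisfy Conditions (A) and (G), and let $K,M,\psi$ be as in \eqref{data}. Suppose that $M$ solves $Q(\ka)=\psi$ for a symmetric $C^2$ function $Q$, and that on $M$
\begin{equation}\label{setting}
\frac1{C_0}\le F\le C_0,\qquad Q_i\ge\frac{F_i}{C_0},\qquad \sum Q_i\ka_i\le C_0,\qquad \frac{Q_p-Q_q}{\ka_p-\ka_q}\le0.
\end{equation}
For Theorem \ref{suff} we take $Q=F$. Constants in this section depend only on $F,R,C_0$.

In a principal frame $e_1,\dots,e_n$, the linearized operator is
\[
\cL=\sum_iQ_i\nabla_i\nabla_i-\sum_id_\nu\psi(e_i)\nabla_i.
\]
Differentiating the equation gives $\sum_iQ_ih_{iij}=d_X\psi(e_j)+\ka_jd_\nu\psi(e_j)$. Combine this with $X_{ij}=-h_{ij}\nu$, $\nu_i=\ka_ie_i$ and the Codazzi equation. For any $C^2$ function $w$ on $\R^{n+1}$, we get
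\begin{equation}\label{Lw}
\cL w=\sum Q_iD^2w(e_i,e_i)+O(|Dw|),\qquad
\cL\nu=-\Big(\sum Q_i\ka_i^2\Big)\nu+O(1).
\end{equation}
Now differentiate twice and use $h_{jjii}=h_{iijj}+\ka_i\ka_j^2-\ka_i^2\ka_j$. Lemma \ref{ball} and \eqref{setting} give
\begin{equation}\label{Lh}
\cL h_{jj}\ge-\sum_{p,q}Q_{pq}h_{ppj}h_{qqj}
+2\sum_{\ka_p<\ka_1}\frac{Q_p-Q_1}{\ka_1-\ka_p}h_{1pj}^2-C(1+\ka_1\ka_j).
\end{equation}

\begin{lemm}\label{radius}
If a $C^2$ function $\rho$ touches $1/\ka_1$ from below at a point where $\ka_1\ge1$, then at that point
\[
\cL\rho\le\ka_1^{-2}\sum_{p,q}Q_{pq}h_{pp1}h_{qq1}+C(1+|\nabla\rho|^2).
\]
\end{lemm}

\begin{proof}
Apply Lemma \ref{bcd} to $v=1/\rho$, keeping the last sum only for $i=1$. With \eqref{Lh} we obtain
\[
\cL v\ge-\sum Q_{pq}h_{pp1}h_{qq1}+2\sum_{\ka_p<\ka_1}\frac{Q_pv_p^2}{\ka_1-\ka_p}-C\ka_1^2.
\]
Insert this in $\cL\rho=-v^{-2}\cL v+2v^{-3}\sum Q_pv_p^2$. Since $\ka_p\ge0$, the terms in $v_p^2$ with $\ka_p<\ka_1$ have a nonpositive sum. The remaining ones add up to at most $2Q_1\ka_1|\nabla\rho|^2\le2C_0|\nabla\rho|^2$.
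\end{proof}

An inequality of this type is all that we need to know about third derivatives.

\begin{prop}\label{main}
Assume \eqref{setting}. Suppose there is a continuous function $\la$ on $M$, with $\ka_1\le\la\le C_0\ka_1$, such that
\begin{equation}\label{J}
\cL\rho\le C_0(1+|\nabla\rho|^2)
\end{equation}
at every point with $\ka_1\ge C_0$ where a $C^2$ function $\rho$ touches $1/\la$ from below. Then \eqref{E} holds.
\end{prop}

Put
\[
\Lambda=\sup_M\la,\qquad \Lambda_0=\frac1r+\sup_{M\setminus M_r}\la\ \ge1.
\]
We may assume that $\Lambda_0$ is finite and that $\Lambda/\Lambda_0$ exceeds any given constant. Note that every point with $\la>\Lambda_0$ is interior to $M_r$. The proof takes four lemmas, of which the first is algebraic.

\begin{lemm}\label{alg}
For every $b\ge1$ there is $N$ with the following property. Let $0<s\le1$, and let $A\ge0$ and $W$ be symmetric matrices with
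\[
0<F(A)\le b,\qquad \frac sbI\le W\le\frac bsI,\qquad F(W)\ge\frac1b,\qquad F'(A)[W]\le b.
\]
Then the largest eigenvalue $\ka_1$ of $A$ is at most $N/s$.
\end{lemm}

\begin{proof}
Let $e$ be a unit eigenvector for $\ka_1$. For $0\le t\le\ka_1$ we have $t\,e\otimes e\le A$, so concavity gives
\[
F(W+t\,e\otimes e)\le F(A)+F'(A)[W+t\,e\otimes e-A]\le2b.
\]
Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $W$. By Ky Fan's inequalities, the eigenvalue vector of $W+t\,e\otimes e$ is a convex combination of permutations of $(\mu_1+t,\mu_2,\dots,\mu_n)$. Hence
\[
1/b\le F(x,\mu_2,\dots,\mu_n)\le2b\qquad\text{for }\mu_1\le x\le\ka_1.
\]
At these points \eqref{basic} gives
\[
\sum F_i\le F/\mu_n\le2b^2/s,\qquad \sum_{i\ge2}F_i\mu_i^2\le\mu_1F\le2b^2/s.
\]
By Condition (G) there is $N_0\ge b$ such that $x^2F_1\ge cx-4b^2/s\ge cx/2$ for $N_0/s\le x\le\ka_1$. Integrating $F_1$ over this interval, we find $\frac c2\log(s\ka_1/N_0)\le2b$.
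\end{proof}

Let $g$ be the gauge function of $K$. It is convex, positively homogeneous of degree one, $R$-Lipschitz, and equal to $1$ on $\partial K$. Fix a smooth radial probability density $\chi$ supported in the unit ball of $\R^{n+1}$, and define
\[
w_s(X)=\int g(X+sy)\chi(y)\,dy,\qquad \omega(X,s)=\frac{w_s(X)-1}{s}\quad(X\in\partial K).
\]
The number $\omega(X,s)$ measures the corner of $K$ seen at $X$ at scale $s$. By convexity it is nondecreasing in $s$. Moreover
\begin{equation}\label{omega}
0\le\omega\le R,\qquad |\omega(X,s)-\omega(Y,s)|\le R|X-Y|/s.
\end{equation}

\begin{lemm}\label{moll}
Let $X\in M_r$ and $s\le r/(4R^3)$. Let $W$ be the restriction of $D^2w_s(X)$ to $T_XM$. Then
\[
0\le W\le\frac CsI,\qquad F(W)\ge c.
\]
Furthermore, there is $Y\in M$ with $|Y-X|\le2R^2s$ and $\ka_1(Y)\ge c\,\omega(X,s)/s$.
\end{lemm}

\begin{proof}
The bounds on $W$ hold because $g$ is convex and Lipschitz. For $|Z-X|\le s$, put $Y=Z/g(Z)$. Then $|Y-X|\le2R^2s\le r/(2R)$, so $Y\in M$. Differentiating $g=1$ twice along $M$ and using homogeneity, we get
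\begin{equation}\label{gauge}
D^2g(Z)(\xi,\xi)=\frac{h_Y(\pi\xi,\pi\xi)}{g(Z)\langle Y,\nu(Y)\rangle},
\end{equation}
where $\pi$ is the projection onto $T_YM$ along the vector $Y$.

Both $\langle Y,\nu(Y)\rangle$ and $\langle Y,\nu(X)\rangle$ are at least $1/(2R)$. Thus $\pi:T_XM\to T_YM$ and its inverse are bounded. The ordered eigenvalues of $D^2g(Z)|_{T_XM}$ are therefore at least $c\ka_i(Y)$, and $F(D^2g(Z)|_{T_XM})\ge c$ by \eqref{basic}. Jensen's inequality gives $F(W)\ge c$.

Finally, Taylor's formula gives $\omega(X,s)\le s\max_{|Z-X|\le s}|D^2g(Z)|$. The last assertion now follows from \eqref{gauge}.
\end{proof}

Next we show that large curvature produces a corner.

\begin{lemm}\label{corner}
There are constants $\gamma,C_1>0$ and a point $X_1\in M_r$ such that $\omega(X_1,s)\ge2\gamma$ for all $s\ge C_1/\Lambda$.
\end{lemm}

\begin{proof}
Choose $X_0\in M_r$ with $\la(X_0)=\Lambda$, and write $\nu_0=\nu(X_0)$. For a constant $B\ge1$ to be fixed, put $B'=B(R^2+1)$ and $\varepsilon=e^{-B'}$. Consider the test function $\log\la+\varphi$, where
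\[
\varphi=\frac B2\big(|X|^2+|\nu-\nu_0|^2\big)-\varepsilon\Lambda\langle X_0-X,\nu_0\rangle.
\]
Let $X_1$ be a maximum point on the compact set $\{X\in M_r:|\nu-\nu_0|\le1/B\}$. On this set the first term of $\varphi$ lies in $[0,B']$, and $\langle X_0-X,\nu_0\rangle\ge0$ by convexity. Comparison with $X_0$ gives
\begin{equation}\label{height}
\la(X_1)\ge\varepsilon\Lambda,\qquad \langle X_0-X_1,\nu_0\rangle\le\frac{B'}{\varepsilon\Lambda}.
\end{equation}
As $\Lambda/\Lambda_0$ is large, $X_1$ is interior to $M_r$, and $\ka_1(X_1)$ exceeds $B$, $C_0$ and the threshold in Condition (G).

Suppose that $|\nu(X_1)-\nu_0|<1/B$. By \eqref{Lw} and \eqref{height}, at $X_1$ we have
\[
|\nabla\varphi|\le C\ka_1,\qquad
\cL\varphi\ge\frac B2\sum Q_i(1+\ka_i^2)-C\ka_1\ge(cB-C)\ka_1,
\]
with $c,C$ independent of $B$. On the other hand, $\rho=e^{\varphi-\varphi(X_1)}/\la(X_1)$ touches $1/\la$ from below at $X_1$. There $|\nabla\rho|\le C$ and $\cL\rho\ge\rho\,\cL\varphi$, so \eqref{J} gives $\cL\varphi\le C\ka_1$. We fix $B$ so large that this is a contradiction.

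Thus $|\nu(X_1)-\nu_0|=1/B$. For $j=0,1$, the vectors $\ell_j=\nu(X_j)/\langle X_j,\nu(X_j)\rangle$ have length at least $1/R$, so $|\ell_0-\ell_1|\ge1/(RB)$. They satisfy $g\ge\langle\ell_j,\cdot\rangle$, and \eqref{height} gives $\langle\ell_j,X_1\rangle\ge1-C/\Lambda$. Hence
\[
\omega(X_1,s)\ge\int\max_j\langle\ell_j,y\rangle\,\chi\,dy-\frac C{\Lambda s}
=\frac12\int|\langle\ell_0-\ell_1,y\rangle|\,\chi\,dy-\frac C{\Lambda s}.
\]
The last integral is at least a positive constant.
\end{proof}

Set $\theta=\gamma/R^2$ and
\[
m(s)=\max_{X\in M_r}\big(\omega(X,s)+\theta|X|^2\big)\in[0,R+\gamma].
\]
The next lemma says that points with curvature much larger than $1/s$ stay a definite amount below this maximum.

\begin{lemm}\label{gap}
There is a constant $N\ge1$ such that, for $s\le1/(4R^3\Lambda_0)$ and all $X\in M_r$,
\[
\omega(X,s)+\theta|X|^2-\frac1{s\la(X)}\le m(s)-\frac1N.
\]
\end{lemm}

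\begin{proof}
Let $Z$ maximize the left side on $M_r$. It suffices to show that $s\la(Z)\le N$. This is clear if $\la(Z)\le\Lambda_0$ or $\ka_1(Z)\le C_0$.

Otherwise $Z$ is an interior point. For a suitable constant, the function $\rho=w_s+\theta s|X|^2+\mathrm{const}$ touches $1/\la$ from below at $Z$. Its gradient in $\R^{n+1}$ is bounded. So \eqref{J}, \eqref{Lw} and \eqref{setting} give
\[
F'(h)[W+2\theta sI]\le C\quad\text{at }Z,
\]
with $W$ as in Lemma \ref{moll}. By that lemma, we may apply Lemma \ref{alg} to the matrices $h$ and $W+2\theta sI$. This bounds $s\ka_1(Z)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $T$ be a large constant, and suppose that
\[
C_1/\Lambda\le s,\qquad Ts\le1/(4R^3\Lambda_0).
\]
Let $X\in M_r$ attain $m(s)$. Lemma \ref{corner} gives $m(s)\ge2\gamma$, so $\omega(X,s)\ge\gamma$. By Lemma \ref{moll} there is $Y\in M$ with $|Y-X|\le2R^2s$ and $\la(Y)\ge c/s$. For large $T$ this exceeds $\Lambda_0$, so $Y\in M_r$.

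Apply Lemma \ref{gap} at the point $Y$ and the scale $Ts$. Using \eqref{omega}, $s\le1/T$ and the monotonicity of $\omega$, we get
\[
m(Ts)-\frac1N\ge\omega(Y,Ts)+\theta|Y|^2-\frac CT
\ge\omega(X,Ts)+\theta|X|^2-\frac{C'}T\ge m(s)-\frac{C'}T,
\]
with $C'$ independent of $T$. Fix $T\ge2NC'$. Then $m(Ts)\ge m(s)+1/(2N)$.

Starting from $s=C_1/\Lambda$, this step can be repeated at most $2N(R+\gamma)$ times. So for an integer $j>2N(R+\gamma)$ we must have $T^jC_1/\Lambda>1/(4R^3\Lambda_0)$. That is, $\Lambda\le C\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suff}]
Take $Q=F$ and $\la=\ka_1$. Then \eqref{setting} follows from \eqref{data} and \eqref{basic}. Since $(F_{pq})\le0$, Lemma \ref{radius} gives \eqref{J}.
\end{proof}

\section{The polynomial type}

We begin with a simple test for Condition (G). Let $F$ satisfy Condition (A), and suppose that for some fixed $t>1$ and all ordered $\ka$,
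\begin{equation}\label{double}
F(t\ka_1,\ka_2,\dots,\ka_n)\ge2F(\ka).
\end{equation}
Concavity then gives $(t-1)\ka_1F_1\ge F$, so Condition (G) holds.

\begin{proof}[Proof of Theorem \ref{poly}(i)]
Write $Q=\sum c_\beta\ka^\beta$. Since $Q$ is increasing and $Q(0)=0$,
\[
Q(\ka)=\max_{y\in[0,1]^n}|Q(y_1\ka_1,\dots,y_n\ka_n)|.
\]
All norms on polynomials in $y$ of bounded degree are equivalent. Hence $Q(\ka)$ is comparable to $\max_\beta|c_\beta|\ka^\beta$, uniformly on $\overline\Gamma_n$. For ordered $\ka$, symmetry shows that this maximum is attained at some $\beta\neq0$ with $\beta_1\ge\dots\ge\beta_n$, and so with $\beta_1\ge1$. Therefore $Q(t\ka_1,\ka_2,\dots,\ka_n)\ge ctQ(\ka)$ for $t\ge1$.

It follows that every positive power of $Q$ satisfies \eqref{double}. We apply Theorem \ref{suff} to the corresponding power of the equation.
\end{proof}

Now let $Q=\sum_{s\ge l}\alpha_s\sigma_s$, with $\alpha_s\ge0$ and $\alpha_l>0$. If $l=1$, the equation itself bounds $\ka_1$. We assume $l\ge2$ and estimate how far $\log Q$ is from being concave.

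We use two standard facts about the G\aa rding cone $\Gamma_k$, the component of $\{\sigma_k>0\}$ that contains the positive cone \cite{Ga}. For $x\in\Gamma_k$ and real $\xi$, the polynomial $t\mapsto\sigma_k(x+t\xi)$ has only real roots. Also, deleting an entry maps $\Gamma_k$ into $\Gamma_{k-1}$.

\begin{lemm}\label{almost}
Let $\ka\in\overline\Gamma_n$ be ordered, with $\ka_l>0$ sufficiently small. Put $\|\xi\|^2=\sum_p\xi_p^2/(\ka_p+\ka_l)^2$. Then
\[
\sum_{p,q}(\log Q)_{pq}\xi_p\xi_q\le\Big(C\ka_l^2-c\,\frac{\ka_l}{\ka_{l-1}}\Big)\|\xi\|^2.
\]
\end{lemm}

\begin{proof}
Let $Q^0=\alpha_l\sigma_l+\alpha_{l+1}\sigma_{l+1}$, with $\alpha_{n+1}=0$. If $\|\xi\|\le1$ and $s\ge l$, the coefficients of $t\mapsto\sigma_s(\ka+t\xi)$ are bounded by $C\ka_1\cdots\ka_l\,\ka_l^{s-l}$. Also $Q^0(\ka)\ge\alpha_l\ka_1\cdots\ka_l$. So the second derivative of $\log(Q/Q^0)$ in any direction $\xi$ is at most $C\ka_l^2\|\xi\|^2$. It remains to treat $\log Q^0$.

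If $\alpha_{l+1}=0$, put $k=l$ and $x=\ka$. Otherwise put $k=l+1$, let $x$ be the decreasing rearrangement of $(\ka,\alpha_l/\alpha_{l+1})$, and give $\xi$ a zero entry in the new position. In both cases $Q^0$ is a constant multiple of $\sigma_k(x)$. Since $\ka_l$ is small, $x_k=\ka_l$ and $x_{k-1}\le\ka_{l-1}$.

Write $\sigma_k(x+t\xi)=\sigma_k(x)\prod_j(1+t\tau_j)$ with real $\tau_j$. The second derivative of $\log Q^0$ in the direction $\xi$ is $-\sum\tau_j^2$. By homogeneity, it is enough to show that $\sum\tau_j^2<1$ implies $\|\xi\|^2\le Cx_{k-1}/x_k$.

If $\sum\tau_j^2<1$, both vectors $y=x\pm\xi$ lie in $\Gamma_k$. The sum $\Sigma=\sum_{q\ge k}y_q$ is then positive for both signs, so $\Sigma\le Cx_k$. For $p<k$ the vector $(y_p,y_k,y_{k+1},\dots)$ lies in $\Gamma_2$, which gives
\[
\sum_{q\ge k}y_q^2<2y_p\Sigma+\Sigma^2.
\]
Hence $y_p>-\Sigma/2$ for both signs, and so $|\xi_p|\le Cx_p$. Taking $p=k-1$, we then get $\sum_{q\ge k}\xi_q^2\le Cx_{k-1}x_k$. These two bounds prove the claim.
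\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}(ii)]
Take $F=\sigma_l^{1/l}$, which satisfies Conditions (A) and (G). The equation and Maclaurin's inequalities $\sigma_s\le C\sigma_l^{s/l}$ give $c\le\sigma_l\le C$ on $M$. Since $Q_i\ge\alpha_l(\sigma_l)_i$ and $Q_p-Q_q=(\ka_q-\ka_p)Q_{pq}$, all of \eqref{setting} holds. By Proposition \ref{main}, we only have to verify \eqref{J} where $\ka_1$ is large.

\smallskip
\emph{Case 1: $l\ge3$.} Here
\[
(\ka_{l-1}\ka_l)^{(l-1)/2}\le\ka_2\cdots\ka_l\le C/\ka_1.
\]
By Lemma \ref{almost}, the Hessian of $\log Q$ is nonpositive when $\ka_1$ is large. Thus $\sum Q_{pq}h_{pp1}h_{qq1}\le(\nabla_1\psi)^2/\psi\le C\ka_1^2$. Lemma \ref{radius} now gives \eqref{J} with $\la=\ka_1$.

\smallskip
\emph{Case 2: $l=2$.} Let the indices $a,b$ run from $2$ to $n$, and put
\[
v=\frac1{\ka_1},\qquad P=\sum_a\ka_a^2,\qquad S=\sum_{i,a,b}Q_ih_{abi}^2.
\]
The function $P$ is bounded on $M$. We take $\la=\ka_1e^{\beta P}$ for a large constant $\beta$.

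Where $\ka_1$ is large, it is a simple eigenvalue, so $v$ and $P$ are $C^2$. There $\ka_2$, $Q_1$ and $1/Q_a$ are all comparable to $v$. Since $v_i=-v^2h_{11i}$, Lemma \ref{almost} and the differentiated equation give
\begin{equation}\label{two}
\sum Q_{pq}h_{ppi}h_{qqi}\le C\Big(1+\ka_i^2+v_i^2+\sum_ah_{aai}^2\Big).
\end{equation}
By Lemma \ref{radius}, it follows that
\begin{equation}\label{Lv}
\cL v\le CvS+C(1+|\nabla v|^2).
\end{equation}

For a simple eigenvalue, the second formula of Lemma \ref{bcd} holds with equality for $\ka_1$ itself. Differentiating $P=|h|^2-\ka_1^2$, we therefore find
\[
\cL P=2S-4\sum_{i,a}\frac{\ka_aQ_i}{\ka_1-\ka_a}h_{1ai}^2+2\sum_a\ka_a\cL h_{aa}.
\]
In the middle sum, the terms with $i=1$ contribute at least $-C|\nabla v|^2/v$. We combine the terms with $i=b$ with the second sum in \eqref{Lh}. The result is
\[
-4\sum_{a,b}\ka_a\Big(\frac{Q_b}{\ka_1-\ka_a}-\frac{Q_b-Q_1}{\ka_1-\ka_b}\Big)h_{1ab}^2\ge-Cv^2S,
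\]
because the bracket is $O(v^2)$. By \eqref{two}, the rest of $2\sum\ka_a\cL h_{aa}$ is at least $-Cv(1+|\nabla v|^2+vS)$. For small $v$ we conclude that
\begin{equation}\label{LP}
v\cL P\ge vS-C(1+|\nabla v|^2).
\end{equation}

From $P_i=2\sum_a\ka_ah_{aai}$ we also have
\[
\sum Q_iP_i^2\le Cv^2S,\qquad |\nabla P|^2\le CvS,\qquad
2\Big|\sum Q_iv_iP_i\Big|\le\frac12vS+C|\nabla v|^2.
\]
Let $\rho=1/\la=ve^{-\beta P}$. For $\beta\ge1$, \eqref{Lv} and \eqref{LP} give
\begin{align*}
e^{\beta P}\cL\rho&=\cL v-\beta v\cL P-2\beta\sum Q_iv_iP_i+\beta^2v\sum Q_iP_i^2\\
&\le\Big(C-\frac\beta2+C\beta^2v^2\Big)vS+C\beta(1+|\nabla v|^2).
\end{align*}
Moreover $|\nabla v|^2\le2e^{2\beta P}|\nabla\rho|^2+C\beta^2v^3S$. The constants $C$ do not depend on $\beta$. Fix $\beta>2C$. When $v$ is small enough, the total coefficient of $vS$ is negative, and $1/\la$ satisfies \eqref{J} with a larger $C_0$. So does every function touching it from below.
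\end{proof}

\section{Discussion of necessity}

In this section we prove the remaining half of Theorem \ref{nec}. We first record two consequences of Condition (R).

\begin{lemm}\label{reg}
Assume Conditions (A) and (R). If $\ka,\ka'\in\Gamma_n$ and $1/t\le\ka_j'/\ka_j\le t$ for all $j$, then $F_i(\ka')\le t^CF_i(\ka)$. Moreover, for $A>0$ and symmetric $B$,
\begin{equation}\label{second}
0\le-F''(A)[B,B]\le CF'(A)[BA^{-1}B].
\end{equation}
\end{lemm}

\begin{proof}
Condition (R) says that $\log F_i$ is Lipschitz in the variables $\log\ka_j$. This is the first assertion. Applying it to a transposition gives $F_p\ge(\ka_q/\ka_p)^CF_q$ for $\ka_p>\ka_q$. Hence
\[
0\le\frac{F_q-F_p}{\ka_p-\ka_q}\le C\frac{F_q}{\ka_p}.
\]
Condition (R) also gives $F_{pq}^2\le CF_pF_q/(\ka_p\ka_q)$. In an eigenbasis of $A$ we have $F'(A)[BA^{-1}B]=\sum_{p,q}F_qB_{pq}^2/\ka_p$, so \eqref{second} follows from Lemma \ref{ball}.
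\end{proof}

\begin{lemm}\label{states}
Assume Conditions (A) and (R), and suppose that Condition (G) fails. Then there is a sequence of ordered points $\ka\in\Gamma_n$ along which $F$ stays between two positive constants and
\[
\ka_1\to\infty,\qquad \ka_1\ka_n\ge1,\qquad \cT(\ka)/\ka_1\to0.
\]
\end{lemm}

\begin{proof}
By continuity, there is a sequence in $\Gamma_n$ with all these properties except possibly $\ka_1\ka_n\ge1$. Put $\tilde\ka_i=\ka_i+1/\ka_1$. Concavity gives $F(\tilde\ka)-F(\ka)\to0$ and $\sum F_i(\tilde\ka)\le\sum F_i(\ka)$. Let $\zeta_i=\ka_i^2/(2\ka_1)\le\ka_i/2$. By concavity and monotonicity,
\[
\sum F_i(\tilde\ka)\zeta_i\le F(\tilde\ka)-F(\ka-\zeta)\le o(1)+\sum F_i(\ka-\zeta)\zeta_i.
\]
The right side tends to zero by Lemma \ref{reg}. So the points $\tilde\ka$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
Suppose that Condition (G) fails, and let $H$ be large. We construct a solution for which \eqref{E} requires a constant at least $cH$, while $R$ is independent of $H$. Below, $C_H$ may depend on $H$, but $c$ and $C$ may not. Take $\ka$ from Lemma \ref{states}, with $\ka_1\ge1$ and with $\varepsilon=\cT(\ka)/\ka_1$ small in terms of $H$.

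\smallskip
\emph{Step 1: the hypersurface.} Choose $\eta\in C_c^\infty(B_{1/2})$ on $\R^n$ with
\[
|\eta|,|D\eta|\le1,\qquad D^2\eta\ge-\tfrac14I,\qquad \eta_{11}(0)\ge H.
\]
It is obtained by cutting off a small multiple of $|z|$ and mollifying. Put
\[
A_0=\operatorname{diag}(\ka),\qquad J=I+A_0,\qquad d=1+\ka_1,\qquad E=J^2/d.
\]
Since $1/\ka_1\le\ka_i\le\ka_1$, we have $E\le2A_0$. On the ellipsoid $\{|Jx|<1\}$, let
\[
u(x)=\tfrac12\langle A_0x,x\rangle+\eta(Jx)/d.
\]
Then $|Du|\le2$. In terms of $z=Jx$, the Hessian of $u$ is
\[
A(z)=A_0+JD^2\eta(z)J/d,\qquad \tfrac12A_0\le A(z)\le C_HA_0.
\]

Extend $u$ to $\R^n$ as the supremum of its tangent planes. Set
\[
K=\{(x,t):|x|\le2,\ u(x)-8\le t\le8\},
\]
so that $B_1\subset K\subset B_{14}$. Let $M$ be the graph of $u-8$ over the ellipsoid. Its principal curvatures are the eigenvalues of $a(p)A(z)a(p)$ at $p=Du$, where
\[
a(p)=(1+|p|^2)^{-1/4}(I+p\otimes p)^{-1/2}.
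\]
For $r=1/(2d)$, the set $M_r$ contains the graph over $\{|z|\le1/2\}$. So the curvatures are at most $d$ on $M\setminus M_r$, while the largest one is at least $cHd$ at $x=0$. Thus \eqref{E} requires a constant at least $cH/3$. It remains to find an equation for $M$ with uniformly bounded data.

\smallskip
\emph{Step 2: the right hand side.} On $M$ we have
\[
x+Du=\Phi(z):=z+JD\eta(z)/d.
\]
The matrix $D\Phi$ is bounded by $C_H$ and is conjugate to $I+J^{1/2}D^2\eta J^{1/2}/d\ge\frac34I$. Also $\Phi$ is the identity outside $B_{1/2}$. So $\Phi$ is a diffeomorphism of $\R^n$, and the first two derivatives of $\Phi^{-1}$ are bounded by $C_H$. For $|p|\le3$ and $z\in\R^n$, put
\[
\cA=a(p)A(z)a(p),\qquad \Psi(p,z)=F(\cA).
\]
Fix a cutoff function $0\le\zeta\le1$, equal to $1$ for $|p|\le2$ and supported in $\{|p|<3\}$. For $X=(x,t)$ and $\nu=(p,-1)/\sqrt{1+|p|^2}$, define
\[
\psi(X,\nu)=\zeta(p)\,\Psi\big(p,\Phi^{-1}(x+p)\big)+1-\zeta(p),
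\]
and let $\psi=1$ for all other $\nu$. Then $M$ solves \eqref{eq}. We claim that
\begin{equation}\label{claim}
\begin{gathered}
|\Psi_z|+|\Psi_{zz}|\le C_H\varepsilon,\qquad c\le\Psi\le C,\\
|\Psi_p|+|\Psi_{pp}|\le C,\qquad |\Psi_{pz}|\le C_H\sqrt\varepsilon.
\end{gathered}
\end{equation}
For small $\varepsilon$, this gives \eqref{data} with $R$ independent of $H$, and proves the theorem.

\smallskip
\emph{Step 3: proof of \eqref{claim}.} Let $\cE=aEa$, so that $\cE\le4\cA$. From $I+A=D\Phi\,J$ we get $J^2\le C_H(I+A^2)$. Since $aA^2a=\cA a^{-2}\cA\le C\cA^2$, it follows that $\cE\le C_H(I+\cA^2)/d$. The ordered eigenvalues of $\cA$ agree with $\ka$ up to factors $C_H$. So Lemma \ref{reg} gives
\begin{equation}\label{small}
F'(\cA)[\cE]\le C_H\varepsilon.
\end{equation}
Every first or second $z$-derivative $B$ of $\cA$ satisfies $\pm B\le C_H\cE$. Consequently $B\cA^{-1}B\le4B\cE^{-1}B\le C_H\cE$. Now \eqref{second} and \eqref{small} give the first bound in \eqref{claim}. The second follows from the first, because $\Psi=F(aA_0a)$ is comparable to $F(\ka)$ for $|z|\ge1/2$.

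For the other two bounds, fix $(p_0,z_0)$. Choose an orthonormal basis in which $\cA_*=\cA(p_0,z_0)$ is diagonal with decreasing entries. Factor $a(p)a(p_0)^{-1}=O(p)U(p)$, where $O$ is orthogonal and $U$ is upper triangular with positive diagonal. Then $U(p_0)=I$, the first two derivatives of $U$ are bounded by $C$, and
\[
\Psi(p,z)=F\big(U(p)\,\cA(p_0,z)\,U(p)^T\big).
\]
As $U$ is upper triangular, the first two derivatives of $\cA_*^{-1/2}U\cA_*^{1/2}$ are also bounded by $C$. So at $p_0$, every first or second $p$-derivative $\tilde B$ of $U\cA_*U^T$ satisfies $\pm\tilde B\le C\cA_*$. By \eqref{basic} and \eqref{second}, $|\Psi_p|+|\Psi_{pp}|\le C\Psi\le C$.

Finally, a mixed derivative of $\Psi$ at $(p_0,z_0)$ has the form
\[
F''[\tilde B,B]+2\sum_{i\le j}F_i\,(\partial_pU)_{ij}B_{ji}.
\]
The first term is bounded by $C_H\sqrt\varepsilon$, by the Cauchy-Schwarz inequality for $-F''$. In the second, $|B_{ji}|\le C_H(\cE_{ii}+\cE_{jj})$ and $F_i\le F_j$. By \eqref{small} it is bounded by $C_H\varepsilon$.
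\end{proof}

\section{The conclusion}

The examples of Section 4 have a boundary. When $F$ stays bounded as one curvature tends to infinity, there are closed examples too. This extends the counterexample for quotients in \cite{GRW}.

\begin{prop}\label{rot}
Let $F$ satisfy Condition (A) and be homogeneous of degree one. If $F(t,1,\dots,1)$ is bounded as $t\to\infty$, then \eqref{closed} fails for some $R$.
\end{prop}

\begin{proof}
The function $f(s)=F(1/s,1,\dots,1)$ has negative derivative on $(0,1]$ and a finite limit $f(0)$. Fix a smooth even function $0\le\zeta\le1$, supported in $(-\pi/6,\pi/6)$, with $\zeta(0)=1$. For $0<\tau<1$ and $|\vartheta|\le\pi/2$, define $s(\vartheta)\in(0,1]$ and $q(\vartheta)$ by
\begin{gather*}
f(s(\vartheta))=G(\vartheta):=f(1)+\tau\zeta(\vartheta)\big(f(0)-f(1)\big),\\
q(\vartheta)=\exp\int_0^\vartheta(1-s(y))\tan y\,dy.
\end{gather*}
Then $1\le q\le2$, and $q$ equals a constant $q_0$ for $|\vartheta|\ge\pi/6$.

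Rotate the curve
\[
\Big(q(\vartheta)\cos\vartheta,\ \int_0^\vartheta s(y)q(y)\cos y\,dy\Big)
\]
about the $x_{n+1}$-axis. Its tangent vector is $sq\,(-\sin\vartheta,\cos\vartheta)$. We obtain a closed strictly convex $C^4$ hypersurface with two spherical caps, on which $\vartheta$ is the latitude of the normal. It lies between two fixed balls centered at the origin. Its principal curvatures are $1/(sq),1/q,\dots,1/q$, so $F(\ka)=G/q$.

Write $X=(X',x_{n+1})$. For $|\vartheta|\le\pi/3$ we have $|X'|\ge1/2$ and $F(\ka)=G(\vartheta)\cos\vartheta/|X'|$. For $|\vartheta|\ge\pi/6$ we have $F(\ka)=f(1)/q_0$. Joining these two expressions by fixed cutoff functions gives a right hand side $\psi(X,\nu)$ that satisfies \eqref{data} uniformly in $\tau$. But on the equator $\ka_1=1/s(0)\to\infty$ as $\tau\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
If $\gamma_1>0$, then \eqref{double} holds for large $t$, and Theorem \ref{suff} applies. If $\gamma_1\le0$, then $F(t,1,\dots,1)$ is bounded, and Proposition \ref{rot} applies.
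\end{proof}

As an example, let $1\le l<k\le n$ and $0\le t\le1$, and consider
\[
\frac{\sigma_k(\ka)}{\sigma_l(\ka)^t}=\psi(X,\nu).
\]
The $(k-tl)$-th root of the left side is a weighted geometric mean of $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_l)^{1/(k-l)}$, so it satisfies Condition (A). It has $\gamma_1=(1-t)/(k-tl)$. Hence closed convex solutions satisfy \eqref{closed} for every $t<1$, and the estimate fails only for the quotient itself.

The necessity in Theorem \ref{nec} concerns the estimate \eqref{E}. Outside the class of Theorem \ref{mono}, we do not claim that \eqref{closed} alone implies Condition (G). Our proofs also use the convexity of $M$, in Lemma \ref{radius} and in the study of $\omega$, and they do not cover general admissible solutions.

\end{document}
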